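\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Split}{\textsf{Split}}
\newcommand{\Trim}{\textsf{Trim}}
\newcommand{\Amplify}{\textsf{Amplify}}

\title{Exact Balance at the Log-Density Threshold -- an $O(n^{1/4+\eps})$ Approximation for Minimum Hypergraph Bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum Hypergraph Bisection asks for a partition of the $n$ vertices of a hypergraph into two equal halves that cuts the least weight of hyperedges. R\"acke, Schwartz and Stotz gave an $\tilde O(\sqrt n)$ approximation, and ruled out $n^{1/4-\eps}$ under the Hypergraph Dense versus Random conjecture.

For every $\eps>0$ we give an $O(n^{1/4+\eps})$ approximation in randomized quasi-polynomial time. This determines the exponent, provided that the conjecture holds against quasi-polynomial time. In polynomial time we obtain $O(n^{1/3+\eps})$. Both algorithms meet the balance constraint exactly and allow hyperedges of any size.

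The hair and backbone steps of the log-density method supply many small sets that are jointly cheap to cut off. We use additive arguments to exchange parts of an optimal solution for computable sets of exactly the same total size, until what remains can be found by dynamic programming.
\end{abstract}

\section{Introduction}

This paper concerns Minimum Hypergraph Bisection: given a hypergraph with $n$ vertices and weighted hyperedges, find a set of exactly $n/2$ vertices that cuts the least weight. The known upper and lower bounds on its approximability are polynomially far apart.

For graphs, Feige and Krauthgamer~\cite{FK} gave an $O(\log^2n)$ approximation and R\"acke~\cite{Racke} improved it to $O(\log n)$. Hypergraphs admit similar ratios if the balance may be violated by a constant factor. R\"acke, Schwartz and Stotz~\cite{RSS} showed that the true problem is very different: under the Hypergraph Dense versus Random conjecture of~\cite{CDM}, it has no $O(n^{1/4-\eps})$ approximation. They also gave an $\tilde O(\sqrt n)$ approximation. To our knowledge this is the best published ratio, even for quasi-polynomial time.

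The exponent $1/4$ originates in the log-density method, which Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan~\cite{BCCFV} introduced for Densest $k$-Subgraph. Their algorithm follows a caterpillar, alternately intersecting a candidate set with the neighborhood of a guessed leaf and expanding it along the backbone. Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM} adapted it to approximate Minimum $k$-Union on $n$ sets within $O(n^{1/4+\eps})$.

Bisection differs from Minimum $k$-Union in two ways. Its cost is not monotone, since a hyperedge inside the solution is free. Consequently, a solution of nearly the right size may be useless: the cheap sets can have many different sizes, and one has to solve a subset-sum problem while finding them.

\subsection{Our results}

\begin{theorem}\label{thm:main}
Fix $\eps>0$. Given a hypergraph with nonnegative weights and an integer $0\le k\le n$, one can find with high probability a set of exactly $k$ vertices whose cut weight exceeds the minimum over such sets by a factor of
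\begin{enumerate}
\item[(a)] $O(n^{1/4+\eps})$, in quasi-polynomial time;
\item[(b)] $O(n^{1/3+\eps})$, in polynomial time.
\end{enumerate}
\end{theorem}

The conjecture in~\cite{CDM} is stated for polynomial time. If it also holds for quasi-polynomial time, then the reduction of~\cite{RSS} shows that the exponent in (a) is optimal. We do not know how to reach $1/4$ in polynomial time.

\paragraph{Outline of techniques.}
A hierarchical decomposition breaks the optimal set into \emph{pieces}, each filling most of a known cluster. Pieces of size at most $n^{1/4}$ are handled by a caterpillar algorithm. It finds other small sets of comparable total size, and a pigeonhole argument exchanges all but about $n^{1/4}$ of the pieces for them.

For larger pieces there are only $n^{3/4}$ candidate clusters per level, and a single hair step suffices. This leaves enough control to search for tuples of sets with a prescribed total size. Either such tuples are plentiful, and some of them can replace pieces, or they are scarce, and the search reveals where the pieces lie. In the end about $n^{1/4}$ pieces remain, and a dynamic program can pay for each separately.

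Several ingredients are borrowed. Hair and backbone steps come from~\cite{BCCFV}, and paying for popular hyperedges in advance comes from~\cite{CDM}. The single hair step is in the spirit of the Red-Blue Set Cover algorithm of~\cite{CMV}. Labeling a decomposition by majority goes back to~\cite{FK}; our decompositions use spreading metrics~\cite{ENRS}, the rounding of~\cite{CKR}, and local improvement of separators as in~\cite{RST}. The reduction to small $k$ follows~\cite{RSS}. The exchange is a standard knapsack proximity argument (see~\cite{EW}), and obtaining equal sums from sunflowers is an idea of Erd\H{o}s and S\'ark\"ozy~\cite{ES}.

\subsection{Organization of paper}

Section~\ref{sec:not} fixes notation, and Section~\ref{sec:random} gives a motivating example. Section~\ref{sec:hier} constructs the decompositions and Section~\ref{sec:cover} the caterpillar algorithm. Section~\ref{sec:exact} achieves exact balance and proves Theorem~\ref{thm:main}.

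\section{Notation and some simplifications}\label{sec:not}

The input is $G=(V,E,w)$, and $S^*$ is an optimal set of size $k$. We write $\partial X$ for the set of hyperedges cut by $X$. The hypergraph $G[X]$ keeps only the hyperedges contained in $X$. The boundary of a Boolean combination of sets lies in the union of their boundaries.

A \emph{hierarchy} is a sequence of partitions of $V$, called levels, that starts with $\{V\}$ and in which each level refines the previous one. Its parts are \emph{clusters}. For a subset $X$ of a cluster $v$, let $\In X$ consist of the hyperedges of $G[v]$ cut by $X$. Let $\Ext X$ consist of the hyperedges that meet $X$ and are not contained in $v$. Thus $\partial X=\In X\cup\Ext X$. Every set function that we minimize exactly is a sum of cut, coverage and modular functions and of terms $-w_e\mathbf 1[e\subseteq X]$. It is therefore submodular and can be minimized in polynomial time~\cite{GLS}.

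Put $\theta=n^\eps$ for a small fixed $\eps$. Let $\rho=\lceil n^{1/4}\rceil$ for part (a) and $\rho=\lceil n^{1/3}\rceil$ for part (b). The symbols $\lesssim$, $\gtrsim$ and $\tilde O$ hide powers of $\log n$ whose exponents depend at most on $\eps$. We take $n$ large enough that these are dominated by the fixed powers of $\theta$ that occur.

To \emph{guess} is to try every possibility and keep the best outcome. Randomized subroutines are repeated so that all calls on the correct branch succeed with high probability.

Appendix~\ref{app} justifies the first two of the following assumptions. The third is removed at the end of Section~\ref{sec:exact}.
\begin{enumerate}
\item The weights are positive integers bounded by a polynomial in the input size, and we know $C_0>0$ with $w(\partial S^*)\le C_0\le2w(\partial S^*)$.
\item $|V|\le n$ and $k\le n/\rho$.
\item We have a \emph{base algorithm}, which solves our problem within a factor $R$, for every prescribed size, on hypergraphs with at most $2n/\rho$ vertices.
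\end{enumerate}

\section{A random model}\label{sec:random}

This section is motivation only. Take $\sqrt n$ hyperedges, all attached to one large unbreakable set. Add $n$ vertices, each lying in a few random hyperedges. Cutting off $\sqrt n$ of them costs about $\sqrt n$. Now plant $\sqrt n$ vertices that use only $n^{1/4-\eps}$ hyperedges. Two of these hyperedges share about $n^{2\eps}$ vertices, whereas two typical hyperedges share almost none. So two hair steps expose the planted set, and this stops working at the exponent $1/4$.

If each vertex is replaced by an unbreakable group, and the groups have different sizes, then exposing a cheap collection of groups is no longer enough. Their sizes may have no subset summing to $k$. Section~\ref{sec:cover} deals with finding cheap collections, and Section~\ref{sec:exact} with the sizes.

\section{Two hierarchies}\label{sec:hier}

Designate some vertices as terminals, and let $\mu(X)$ count the terminals in $X$. For $0<\eta\le1/2$, call a cluster $v$ \emph{full} for a set $A$ if $\mu(v\setminus A)<\eta\mu(v)$.

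\begin{lemma}\label{lem:random}
In polynomial time one can sample a hierarchy with $O(\eta^{-1}\log n)$ levels such that, for each fixed $A$, the maximal full clusters $v$ contain all terminals of $A$ and satisfy
\[\mathbb E\,w\Big(\bigcup_v\partial(A\cap v)\Big)=O(\eta^{-2}\log^2n)\,w(\partial A).\]
\end{lemma}

\begin{proof}
We partition each cluster $v$ with $\mu(v)\ge2$, and copy the others to the next level. For lengths $x_e\in[0,1]$ on $G[v]$, let $d_x$ be the shortest-path distance truncated at $1$. Solve
\[\min\sum_ew_ex_e\quad\text{subject to}\quad\sum_{\text{terminals }z\in v}d_x(u,z)\ge\eta\mu(v)\quad\text{for all }u\in v.\]
This is a linear program once distances are added as variables, and $x\equiv1$ is feasible.

Choose a uniform radius in $[\eta/8,\eta/4]$ and a random order of the vertices of $v$. Assign each vertex to the first vertex within that radius. By the constraint, each part has at most $\frac{1-\eta}{1-\eta/4}\mu(v)\le(1-\eta/2)\mu(v)$ terminals. This bounds the number of levels. A last-level cluster containing a terminal of $A$ is full.

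A hyperedge $e$ is split only if the first ball meeting it does not contain it. For the $i$th closest center to $e$, this requires the radius to lie in an interval of length $x_e$, and that center to precede the $i-1$ closer ones. So $e$ is split with probability $O(\eta^{-1}\log n)x_e$.

Suppose that $v$ is not full. Reset the lengths to $0$ on hyperedges inside $A$ and to $1$ on $\In(A\cap v)$. The constraint holds for $u\in A$, since $u$ is at distance $1$ from $v\setminus A$. For $u\notin A$ no distance decreases. Optimality gives
\[\sum_{e\subseteq A\cap v}w_ex_e\le w(\In(A\cap v)).\]
Each hyperedge counted in the lemma either belongs to $\partial A$, or lies inside $A$ and was split when a cluster that is not full was partitioned. The expected weight of the latter is $O(\eta^{-1}\log n)w(\partial A)$ per level.
\end{proof}

We also need one hierarchy that serves all sets at once. The \emph{pieces} of $A$ are the sets $A_v=A\cap v$, where $v$ ranges over the maximal clusters with $|A\cap v|>|v|/2$.

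\begin{lemma}\label{lem:all}
In polynomial time one can find a hierarchy with $O(\log n)$ levels, ending in singletons, such that with high probability the pieces of every $A$ satisfy $w(\bigcup_v\partial A_v)\lesssim w(\partial A)$.
\end{lemma}

\begin{proof}
We partition a cluster $v$ with $|v|\ge2$ into parts of size at most $2|v|/3$, working in $G[v]$. Let $F$ be the set of hyperedges that the partition splits. We require
\begin{equation}\label{eq:linked}
w(\{e\in F:e\subseteq A\})\le c\log^3n\cdot w(\In A)\quad\text{for all }A\subseteq v\text{ with }|A|\le|v|/2,
\end{equation}
where $c$ is a large constant. Summing over levels, as above, then proves the lemma.

Start with singletons. An \emph{improvement} is a collection of disjoint sets $X_i$, each of size at most $2|v|/3$, such that $w(\bigcup_i\partial X_i)$ is less than the weight of the hyperedges of $F$ contained in some $X_i$. Making the $X_i$ parts, and removing their vertices from the old parts, decreases the integer $w(F)$. So only polynomially many improvements can occur.

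Suppose that $A$ violates~\eqref{eq:linked}. Sample a fresh hierarchy of $G[v]$ from Lemma~\ref{lem:random}, with $\eta=1/4$ and every vertex a terminal. Its full clusters have size at most $2|v|/3$. With probability at least $1/2$, the intersections of $A$ with the maximal ones have boundaries whose union weighs $O(\log^2n)w(\In A)$. Every other hyperedge inside $A$ lies inside one intersection. Hence the intersections from some single level form an improvement.

For each level, we can search for an improvement consisting of one subset of each cluster of size at most $2|v|/3$ by submodular minimization. We stop when repeated trials find none.
\end{proof}

\section{A caterpillar algorithm for covering}\label{sec:cover}

Let $V$ be partitioned into \emph{blocks} $b$, and define $\operatorname{cost}(X)=w(\bigcup_b\partial(X\cap b))$. Put $\alpha=\theta n^{1/4}$.

\begin{theorem}\label{thm:cover}
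Given $U\subseteq V$ and $C>0$, one can find in randomized polynomial time a set $W$ with $\operatorname{cost}(W)\lesssim\alpha C$ and $|W\cap U|\ge\max\{|X\cap U|:\operatorname{cost}(X)\le C\}$.
\end{theorem}

Let $X^*$ attain the maximum, which we may assume is positive. It suffices to cover $\gtrsim|X^*\cap U|$ vertices of $U$, since repeating on the uncovered vertices $\tilde O(1)$ times eliminates the deficit.

Apply Lemma~\ref{lem:random} to each block, with terminal set $U$ and $\eta=1/(100\log n)$. Guess a level and a dyadic range for $\mu(v)\ge1$ whose maximal full clusters hold $\gtrsim\mu(X^*)$ terminals. From now on consider only clusters of this level and range. Among the maximal full ones keep the half, rounded up, with least $w(\In(X^*\cap v))$. After enlarging $C$ by a factor $\tilde O(1)$, with probability at least $1/2$ we have an unknown set $H$ of $t$ clusters and sets $S_v=X^*\cap v$ such that
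\[\mu(v\setminus S_v)\le\eta\mu(v),\qquad w(\In S_v)\le C/t,\qquad w(E^*)\le C\ \text{ for }E^*=\bigcup_{v\in H}\Ext S_v.\]
We guess $t$ and set $P=\alpha C/t$.

\subsection{The algorithm}

Each cluster carries a \emph{list} $L_v$, initially $\Ext v$. We may \emph{pay} for a hyperedge, removing it from the lists. We may also \emph{prune} $L_v$ to $L_v\cap\Ext X$, for a set $X\subseteq v$ with $\mu(v\setminus X)\le3\eta\mu(v)$ and $w(\In X)\le3C/t$.

No list will be pruned more than $3(\log n+2)$ times. So if $L_v$ becomes empty, the intersection $X_v$ of its pruning sets retains half the terminals of $v$, satisfies $w(\In X_v)\lesssim C/t$, and has only paid hyperedges in $\Ext X_v$. Our goal is therefore to empty the lists of $\gtrsim t$, and at most $O(t)$, clusters while paying $\lesssim Pt$.

A \emph{bargain} for given lists is a nonempty set $J$ of at most $2t$ clusters, together with a way to empty their lists while paying $\lesssim P|J|$. Subroutines work on copies of the lists, and payments are made only for the bargains finally used.

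\begin{lemma}\label{lem:split}
There is a polynomial-time procedure $\Split(A,L)$, for a nonempty set $A$ of clusters with lists $L$, that returns either a bargain $J\subseteq A$ with $|J|\le t$, or $O(\log^2n)$ frames covering $A\cap H$. A \emph{frame} $(A',L',\lambda)$ consists of $A'\subseteq A$, a number $\lambda\ge1$, and lists $L'$ obtained from $L$ by pruning and paying $\lesssim Pt$, such that:
\begin{enumerate}
\item $w(L'_v)\le6\lambda P$ for $v\in A'$;
\item each hyperedge is in at most $2\lambda\max\{1,|A|/t\}$ of these lists;
\item $w(L'_v\cap E^*)\ge\lambda P$ for $v\in A'\cap H$.
\end{enumerate}
In either outcome each list is pruned at most $\log n+2$ times.
\end{lemma}

\begin{proof}
A pass has stages $r=2^iP,2^{i-1}P,\dots,P$, where $i\ge0$ is least with $2^iP\ge C$. At stage $r$, for each surviving cluster minimize
\[\frac{\mu(v\setminus X)}{\eta\mu(v)}+\frac{w(\In X)}{C/t}+\frac{w(L_v\cap\Ext X)}r\]
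over $X\subseteq v$. If the minimum is at most $3$, prune by $X$, leaving a list of weight at most $3r$. Otherwise $v$ fails. Then pay for every hyperedge in at least $(r/P)\max\{1,|A|/t\}$ surviving lists. This costs at most $3P\min\{|A|,t\}$.

If $v\in H$ fails, then taking $X=S_v$ shows that $w(L_v\cap E^*)>r$. This cannot happen at the first stage. The clusters failing at a later stage $r$ form a frame with $\lambda=r/P$.

If at least half of $A$ survives the pass, take $t$ survivors, or all if there are fewer, and pay for their lists. This is a bargain. Otherwise start a new pass, with the survivors as $A$ and with their original lists. There are $O(\log n)$ passes.
\end{proof}

We say that $A$ \emph{splits} if frames are returned. A \emph{hair step} in a subset $A''$ of a frame guesses a hyperedge $e$ and produces $\{v\in A'':e\in L'_v\}$.

\begin{lemma}[Hair step]\label{lem:hair}
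Suppose that $A$ splits, let $s=\max\{|A|,t\}$, and let $H'\subseteq H$. For a subset $A''$ of a frame with parameter $\lambda$, some hair step produces $B$ with
\[|B|\le2\lambda s/t,\qquad|B\cap H'|\ge\lambda\alpha|A''\cap H'|/t.\]
Consequently $|A\cap H|\lesssim s/\alpha$.
\end{lemma}

\begin{proof}
Choose $e\in E^*$ with probability proportional to its weight. It lies in the list of each $v\in A''\cap H'$ with probability at least $\lambda P/C=\lambda\alpha/t$. Comparing the two bounds shows that each frame has at most $2s/\alpha$ members of $H$.
\end{proof}

\begin{lemma}[Backbone step]\label{lem:back}
Let $A$ have lists $L$ in which each hyperedge occurs at most $D\ge1$ times, and let $H'\subseteq A\cap H$. There is a \emph{core} $H''\subseteq H'$, with $|H''|\ge|H'|/2$, that has the following property. From any $B\subseteq A$ with $|B|\le t$ that splits with lists $L$, we can compute polynomially many sets $B'\subseteq A$, one of which satisfies
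\[|B'|\le2D|B|,\qquad|B'\cap H''|\gtrsim\frac{\alpha|H'|}t\,|B\cap H''|.\]
\end{lemma}

\begin{proof}
Put $\delta=\alpha|H'|/(8t)=P|H'|/(8C)$. A \emph{routing} of $T\subseteq H'$ is a measure $\nu=\sum_{v\in T}\nu_v\le w$ on hyperedges, where each $\nu_v\ge0$ has mass $P/2$ and is supported on $L_v\cap E^*$. Start with $H''=H'$. While some $T\subseteq H''$ has a routing with
\begin{equation}\label{eq:bad}
\sum_{v\in H''}\min\{\nu(L_v),P/2\}<\delta|T|P/2,
\end{equation}
remove $T$ from $H''$.

Let $\nu^1,\nu^2,\dots$ be the routings used, and suppose that $m>0$ clusters are removed in total. Write $\langle a,b\rangle=\sum_{e\in E^*}a(e)b(e)/w_e$. A cluster $v$ removed at time $j\ge i$ is present at time $i$, and $\langle\nu^i,\nu_v\rangle\le\min\{\nu^i(L_v),P/2\}$. Summing~\eqref{eq:bad} and applying Cauchy--Schwarz,
\[\frac{\delta mP}2>\sum_{i\le j}\langle\nu^i,\nu^j\rangle\ge\frac12\Big\|\sum_i\nu^i\Big\|^2\ge\frac{(mP/2)^2}{2C}.\]
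Thus $m<|H'|/2$.

Given $B$, guess a frame $(B_1,L',\lambda)$ for which $T=B_1\cap H''$ has size $\gtrsim|B\cap H''|$. Compute
\[\bar\nu(e)=\frac{w_e}{2\lambda}\,|\{v\in B_1:e\in L'_v\}|.\]
By the frame properties, $\bar\nu\le w$, its mass is at most $3P|B|$, and it dominates a routing of $T$. The scores $x_v=\min\{1,2\bar\nu(L_v)/P\}$ therefore satisfy $\sum_{v\in A}x_v\le6D|B|$ and $\sum_{v\in H''}x_v\ge\delta|T|$.

Sort $A$ by decreasing score and cut it into segments of length $\lceil D|B|\rceil$. Scores in the $i$th segment are $O(1/i)$. So some segment has $\Omega(\delta|T|/\log n)$ members of $H''$.
\end{proof}

The algorithm first calls \Split\ on all clusters, removing each bargain and calling it again. If $t/2$ clusters are removed, we are done. Otherwise guess a frame $(O,L^0,\lambda_0)$ with $h_0=|O\cap H|\gtrsim t$. We will show how to find a bargain for $L^0$ as long as $O$ retains $h_0/2$ members of $H$. Removing such bargains from $O$ until $h_0/2$ clusters are collected achieves our goal.

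The search runs the following procedure $O(1/\eps)$ times, each time on the previous output. Let $A_0$ result from a hair step in $O$, and call $\Split(A_0,L^0)$. The first input is $A_0$ if $t<\sqrt n$, and $O$ otherwise. The search ends whenever a bargain for $L^0$ appears.

\begin{center}\fbox{\begin{minipage}{0.92\textwidth}
$\Amplify(A)$
\begin{enumerate}
\item Call $\Split(A,L^0)$ and guess a frame $(A',L,\lambda)$. Set $J=\emptyset$.
\item Do the following for all guesses.
\begin{itemize}
\item Take a hair step in $A'\setminus J$, obtaining $B$.
\item While $|B|>t$, at most four times, call $\Split(B,L)$ and replace $B$ by the result of a hair step in one of its frames.
\item If $0<|B|\le t$, take a backbone step from $B$ in $(A'\setminus J,L)$, obtaining $B'$.
\end{itemize}
If a call returns a bargain for $L$, add it to $J$. Then return $J$ as a bargain for $L^0$ if $|J|\ge t$, and otherwise restart Step 2.
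\item If $J\ne\emptyset$, call $\Split(J,L^0)$. Guess one of the sets $B'$. If $|B'|\ge t$, output it. Otherwise output the result $B''$ of a backbone step from $B'$ in $(O,L^0)$.
\end{enumerate}
\end{minipage}}\end{center}

The set returned in Step 2 is a bargain because the payment $\lesssim Pt$ leading from $L^0$ to $L$ is made only once. Each final list passes through at most three calls of \Split, as promised. The search has constant depth and polynomial branching.

\subsection{Performance guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Suppose that no branch finds a bargain for $L^0$. Each hyperedge occurs in at most $D_0=2\lambda_0n/t$ lists of $L^0$. Let $H_1$ be the core of $O\cap H$, so $|H_1|\gtrsim t$. Define
\[h(A)=|A\cap H_1|,\qquad\Phi(A)=\frac{\alpha^4h(A)^2}{t^2\max\{|A|,t\}},\qquad
\kappa=\begin{cases}\lambda_0\alpha^2/t&t<\sqrt n,\\1&t\ge\sqrt n.\end{cases}\]
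Always $\Phi\le\alpha^4$ and $\kappa\ge1$. We show that the first input has $\Phi\ge\theta^3\kappa$, and that each call can multiply $\Phi$ by $\theta$. This is a contradiction after $O(1/\eps)$ calls.

\emph{The first input.} Lemma~\ref{lem:hair} gives $|A_0|\le D_0$ and $h(A_0)\gtrsim\lambda_0\alpha$. If $t<\sqrt n$, then $D_0\ge t$ and $\Phi(A_0)\gtrsim\theta^4\kappa$. If $t\ge\sqrt n$, then $\Phi(O)\gtrsim\theta^4$. In the latter case, since $A_0$ splits, we also have $\lambda_0\alpha\lesssim\max\{D_0,t\}/\alpha$. As $D_0/\alpha\le2\lambda_0\alpha/\theta^2$, this forces $\lambda_0\lesssim t/\alpha^2$, and hence $D_0\lesssim\alpha^2/\theta^4$. In both cases
\begin{equation}\label{eq:D}
D_0\le\kappa\alpha^2.
\end{equation}

\emph{The frame.} Let $\Phi=\Phi(A)\ge\theta^3\kappa$, $h=h(A)$ and $s=\max\{|A|,t\}$. Since $\kappa t/\alpha^2\ge\theta^{-2}$, we have $h^2\ge\Phi t^3/\alpha^4\ge\theta(t/\alpha)^2$. Choose a frame with $h(A')\gtrsim h$, and put $D=2\lambda s/t$. The final $J$ has fewer than $t$ members and is empty or splits. So $h(J)\lesssim t/\alpha\le h/\sqrt\theta$. The core $H_2$ of $(A'\setminus J)\cap H_1$ thus has size $\gtrsim h$. In the last execution of Step 2, every call of \Split\ returns frames.

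\emph{The hairs.} The first hair gives $|B|\le D$ and $|B\cap H_2|\gtrsim D\alpha h/s$. Therefore
\begin{equation}\label{eq:B}
|B\cap H_2|^2/|B|\gtrsim D\alpha^2h^2/s^2.
\end{equation}
If $t\ge\sqrt n$, then $(h/s)^2=\Phi t^2/(\alpha^4s)\ge\theta^3/\alpha^4$, so $|B\cap H_2|\gtrsim\theta^{3/2}|B|/\alpha$. The last assertion of Lemma~\ref{lem:hair} then rules out $|B|>t$.

If $t<\sqrt n$, each further hair can multiply the left side of~\eqref{eq:B} by $\gtrsim\alpha^2/t\ge\theta^2$, and the density $|B\cap H_2|/|B|$ by $\gtrsim\alpha$. The density lies in $[1/n,1]$, so within four hairs we reach $|B|\le t$ with~\eqref{eq:B} intact.

\emph{The backbone.} Lemma~\ref{lem:back} and~\eqref{eq:B} give a set $B'$ with
\[\varphi:=\frac{\alpha^4h(B')^2}{t^2|B'|}\gtrsim\frac{\alpha^4}{t^2}\cdot\frac{D\alpha^2h^2}{s^2}\cdot\frac{\alpha^2h^2}{t^2D}=\Phi^2.\]
If $|B'|\ge t$, then $\Phi(B')=\varphi$. Otherwise $|B''|\le2D_0|B'|$ and $h(B'')\gtrsim\alpha h(B')$. When $2D_0|B'|\ge t$, inequality~\eqref{eq:D} gives $\Phi(B'')\gtrsim\varphi\alpha^2/D_0\ge\varphi/\kappa$. When $2D_0|B'|<t$, necessarily $t\ge\sqrt n$. Using $h(B')\ge h(B')^2/|B'|=\varphi t^2/\alpha^4$, we then get
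\[\Phi(B'')\gtrsim\alpha^6h(B')^2/t^3\ge\varphi^2t/\alpha^2\ge\varphi^2/\theta^2\ge\varphi.\]
In every case the output has potential $\gtrsim\Phi^2/\kappa\ge\theta^3\Phi$, and so at least $\theta\Phi$.
\end{proof}

\section{An algorithm with exact balance}\label{sec:exact}

Fix the hierarchy of Lemma~\ref{lem:all}. Boundaries are taken in the original $G$ unless stated otherwise.

\subsection{The algorithm}

The algorithm \emph{buys} hyperedges, which it may later cut at no further charge. To \emph{acquire} a set is to buy its boundary. Acquired sets have at most $2n/\rho$ vertices, and $Z$ denotes their union.

The analysis maintains a \emph{witness} $S$ of size exactly $k$, and disjoint sets $A,Q\subseteq S^*$. These are unknown to the algorithm. Between epochs they satisfy
\begin{equation}\label{eq:inv}
S\setminus Z=(A\cup Q)\setminus Z.
\end{equation}
Initially $S=A=S^*$ and $Q=Z=\emptyset$. Only vertices of $Z$ are ever added to $S$, so $S\setminus Z\subseteq S^*$ at all times.

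An epoch considers the pieces $A_v$ of $A$. Their clusters are disjoint and have total size at most $2|A|\le2n/\rho$. A piece is \emph{small} if $|v|\le\rho$, and \emph{large} otherwise. Let $p(v)$ be the least number $2^iC_0/n$, for an integer $i\ge0$, that is at least $w(\In A_v)$. A set $X\subseteq v$ \emph{fits} $A_v$ if
\begin{equation}\label{eq:fit}
\frac{\theta|A_v\setminus X|}{|v|}+\frac{w(\{e\in\partial X:e\subseteq A_v\})}{p(v)}\le2.
\end{equation}
Each piece is \emph{settled} in one of two ways.
\begin{itemize}
\item All of $A_v\setminus Z$ is removed from $S$.
\item The piece is given a set $Y_v$, an intersection of $O(\log n)$ sets that fit it. Its \emph{body} $A_v\cap Y_v$ either is added to $Q$, or has its part outside $Z$ (possibly empty) removed from $S$.
\end{itemize}
The new $A$ is the union of the remainders $A_v\setminus Y_v$. This preserves~\eqref{eq:inv}. Every removal will be balanced by adding equally many vertices of $Z$ to $S$. The witness will always be a Boolean combination of acquired sets, pieces and bodies.

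\begin{lemma}\label{lem:epochs}
After $O(1/\eps)$ epochs $A$ is empty. The hyperedges cut by pieces and bodies of all epochs have total weight at most a known bound $C$, with $C_0\le C\lesssim C_0$. In each epoch $\sum_vp(v)\le3C$.
\end{lemma}

\begin{proof}
By~\eqref{eq:fit}, an epoch multiplies $|A|$ by $O(\log n)/\theta$. Its pieces cut weight $\lesssim w(\partial A)$, and $\sum_vp(v)\le C_0+2\sum_vw(\In A_v)$. A hyperedge cut by a body or remainder, but not by its piece, lies inside the piece and is cut by one of the fitting sets. Such hyperedges weigh $O(\log n)\sum_vp(v)$. So all weights in question, including the next $w(\partial A)$, are $\lesssim w(\partial A)+C_0$. Iterate this bound $O(1/\eps)$ times.
\end{proof}

To find fitting sets, let $K$ be a set of disjoint clusters with lists $L_v$. The procedure $\Trim(K,L,r,p)$ chooses sets $X_v\subseteq v$ minimizing
\[\frac1r\,w\Big(\bigcup_{v\in K}(L_v\cap\Ext X_v)\Big)+\sum_{v\in K}\Big(\frac{w(\In X_v)}p+\frac{\theta|v\setminus X_v|}{|v|}\Big).\]
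We write $\Ext$ for the lists $L_v=\Ext v$.

\begin{lemma}\label{lem:trim}
The output satisfies $w(\bigcup_v(L_v\cap\Ext X_v))\le\theta r|K|$, and $w(\In X_v)\le\theta p$ for each $v$. Consider any pieces $A_v$ with $v\in K$ and $p(v)=p$, such that $w(\bigcup_v(L_v\cap\Ext A_v))\le\gamma r$ for some $\gamma\ge1$. Then $X_v$ fails to fit $A_v$ for fewer than $\gamma$ of them.
\end{lemma}

\begin{proof}
For the first two bounds, replace all the sets, or one set, by $\emptyset$. Suppose that $m>0$ pieces are not fitted, and replace $X_v$ by $X_v\cup A_v$ for these. The first term grows by at most $\gamma$. Each affected summand gains at most $w(\In A_v)/p\le1$ and loses the left side of~\eqref{eq:fit}, which exceeds $2$. Optimality gives $m<\gamma$.
\end{proof}

In particular, $Y(v,p)=\Trim(\{v\},\Ext,C,p)$ fits any piece in $v$ with $p(v)=p$, and its boundary weighs at most $4\theta C$ for $p\le3C$. To \emph{reserve} a piece is to give it this set and add its body to $Q$. This requires no action by the algorithm. We reserve $\tilde O(\rho)$ pieces per epoch.

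\begin{center}\fbox{\begin{minipage}{0.92\textwidth}
\textsf{Exact-Cut}$(G,k)$
\begin{itemize}
\item For $O(1/\eps)$ epochs:
\begin{itemize}
\item run the procedure for small pieces (Lemma~\ref{lem:small});
\item in part (a), also run the procedure for large pieces (Lemma~\ref{lem:large}).
\end{itemize}
\item Choose the final set by the dynamic program of Theorem~\ref{thm:step}.
\end{itemize}
\end{minipage}}\end{center}

In part (b) there are at most $2n/\rho^2\le2\rho$ large pieces, and we reserve them all.

\subsection{Small pieces}

\begin{lemma}\label{lem:peel}
Given $U'\subseteq V$, we can acquire sets at cost $\lesssim\theta^2C$ so that $|(S^*\cap U')\setminus Z|\le|U'|/\theta^2$.
\end{lemma}

\begin{proof}
Assume that $U'\ne\emptyset$. Let $\ell$ be the number of levels, and put $\pi=\ell\theta^2C/|U'|$. For each level, minimize $w(\bigcup_v\partial X_v)-\pi\sum_v|X_v\cap U'|$ over subsets $X_v$ of its clusters of size at most $2n/\rho$. Acquire these subsets, at cost at most $\pi|U'|$.

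Adding the pieces of $S^*$ from this level would raise the first term by at most $C$. So they contain at most $C/\pi$ uncovered vertices of $U'$. Sum over the levels.
\end{proof}

\begin{lemma}\label{lem:small}
With $O(1/\eps^2)$ guesses of integers at most $n+1$, in polynomial time and at cost $\lesssim\theta^2\rho C$, all small pieces can be settled, with $O(\rho/\eps)$ of them reserved.
\end{lemma}

\begin{proof}
Let the blocks be the maximal clusters of size at most $\rho$. We describe one round. Let $A'$ be the union of the unsettled small pieces, so $\operatorname{cost}(A')\le C$. Let $Z_0$ be the current $Z$, and set $U=V\setminus Z_0$. Repeat the following $\lceil1/\eps\rceil+1$ times.

Apply Theorem~\ref{thm:cover} repeatedly, obtaining $W_1,W_2,\dots$, each time with the still uncovered vertices of $U$ as terminals. Let $N_i$ be the set of terminals newly covered by $W_i$, and stop when it is empty. Guess the first $i$ with $|N_i\cap S^*|\le|N_i|/\theta$; the last index qualifies. Acquire $W_i\cap b$ for every block $b$. For $U'=N_1\cup\dots\cup N_{i-1}$ we have
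\begin{equation}\label{eq:supply}
|U'|\le\theta|S^*\cap U|,\qquad|N_i\setminus S^*|\ge(1-1/\theta)\,|A'\cap(U\setminus U')|.
\end{equation}
Apply Lemma~\ref{lem:peel} to $U'$, and replace $U$ by $U'\setminus Z$.

Each repetition divides $|S^*\cap U|$ by at least $\theta$, so this set ends up empty. The chosen sets $N_i$ are disjoint. With $Z$ at its final value, every vertex of $A'\setminus Z$ lies in one of the sets $U\setminus U'$. Let $W$ be the union of the chosen $W_i$, minus $Z_0\cup S^*$. Then $W\subseteq Z$ is disjoint from $S$, and~\eqref{eq:supply} gives $|W|\ge(1-1/\theta)|A'\setminus Z|$.

Call the nonempty sets $A_v\setminus Z$ of unsettled small pieces \emph{items}, and the nonempty sets $W\cap b$ \emph{spares}. All have size at most $\rho$. Order the items, and take the longest prefix of total size at most $|W|$.

Suppose that at least $\rho$ of these items remain. For each of their first $\rho+1$ partial sums, starting with $0$, take the first partial sum of the unused spares that is at least as large. The excess lies in $\{0,\dots,\rho-1\}$, so two excesses agree. Hence a nonempty run of items has the same total size as a run of spares. Exchange the two runs in $S$. The unused spares still total at least as much as the remaining items of the prefix, so we can continue until fewer than $\rho$ of those items remain.

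Reserve their pieces, and the piece following the prefix if there is one. Pieces contained in $Z$ are settled trivially. The unsettled items now total at most $|A'\setminus Z|/\theta$, so $\lceil1/\eps\rceil+1$ rounds suffice.
\end{proof}

\subsection{Large pieces}

Here $\rho=\lceil n^{1/4}\rceil$. We treat each level and each of the $O(\log n)$ values $p=p(v)$ separately. If $p>C/\rho$, there are at most $3\rho$ such pieces, and we reserve them. So fix a level and $p\le C/\rho$. Let $\mathcal V$ be the set of clusters of this level with size in $(\rho,2n/\rho]$. Then $|\mathcal V|\le\rho^3$.

A \emph{cell} is a set $K\subseteq\mathcal V$ together with a subset $Y_{K,v}\subseteq v$ for each $v\in K$. A \emph{family} is a collection of polynomially many cells.

\begin{lemma}\label{lem:cells}
After buying weight $\lesssim\theta\rho C$, we can compute $O(\log n)$ families with the following property. Each piece $A_v$ under consideration can be assigned to a cell $K\ni v$ of one family so that:
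\begin{enumerate}
\item $Y_{K,v}$ is an intersection of $O(\log n)$ sets that fit $A_v$;
\item if a family receives $t$ pieces in $m$ cells, then for any $\tilde O(t)$ sets $Y_{K,v}$ from any $\tilde O(m)$ of its cells, the unbought hyperedges in their boundaries weigh $\lesssim\theta\rho C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $L_v=\Ext v$. Run stages $r=C,C/2,\dots$, ending with the first $r\le C/n$. At stage $r$, compute $X_v=\Trim(\{v\},L,r,p)$ for each $v\in\mathcal V$, and replace $L_v$ by $L_v\cap\Ext X_v$. Each list now weighs at most $\theta r$. Buy and remove every hyperedge in at least $\rho^2r/C$ lists, at cost at most $\theta\rho C$.

Denote the resulting lists by $L^r_v$, and the intersection of the sets $X_v$ so far by $X^r_v$. Every unbought hyperedge of $\Ext X_v^r$ is in $L_v^r$.

Associate each piece with the first $r$ for which $w(L^r_v\cap\Ext A_v)>r/2$, or with the last stage if there is none. Lemma~\ref{lem:trim}, with $\gamma=1$, shows that all sets $X_v$ up to this stage fit it.

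For each $r$ we form two families. The first has the single cell $\mathcal V$, with the sets $X_v^r$. The second has a cell $K_e=\{v:e\in L^r_v\}$ for each hyperedge $e$. Its sets are the outputs of $\Trim(K_e,L^r,C/\rho,p)$, intersected with $X^r_v$. Since $|K_e|<\rho^2r/C$, their unbought external hyperedges weigh at most $\theta\rho r$ altogether.

Assign the pieces of the last stage to the first family of that stage. There are at most $n$ of them, and each set of this family has unbought external weight at most $\theta C/n$.

For any other stage $r$, each associated piece has more than $r/2$ weight of its list inside one common set of weight at most $C$. Choosing hyperedges greedily therefore covers all these pieces by $m_r=O((C/r)\log n)$ cells $K_e$. Assign each piece to one such cell. By Lemma~\ref{lem:trim} with $\gamma=\rho$, fewer than $\rho$ pieces per cell are not fitted. Move these to the first family.

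The second family now uses at most $m_r$ cells, and each of its cells has external cost at most $\theta\rho r$. The first receives at most $\rho m_r$ pieces, and each of its sets has external cost at most $\theta r$. This gives property 2 for external hyperedges. Internal hyperedges contribute $\lesssim t\theta p\le3\theta C$.
\end{proof}

Put $g=2\lceil\log_2n\rceil$.

\begin{lemma}\label{lem:sums}
Among any $t\ge1$ integers from $[1,n]$, repetitions allowed, there are at least $t/(2g^2)$ disjoint nonempty subcollections with equal sums, each of size at most $g$.
\end{lemma}

\begin{proof}
If $t<2g^2$, take a single integer. Otherwise at least $\binom tg/(gn)\ge(t/2g)^g$ index sets of size $g$ have the same sum. By the sunflower lemma~\cite{ER}, any family of more than $g!(q-1)^g$ sets of size $g$ contains $q$ sets whose pairwise intersections all coincide. Apply it with $q=\lfloor t/(2g^2)\rfloor+1$ and delete the common intersection.
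\end{proof}

\begin{lemma}\label{lem:large}
Once the small pieces are settled, all large pieces can be settled in quasi-polynomial time, including the guesses, at cost $\lesssim(\theta\rho+R)C$ and with $\tilde O(\rho)$ of them reserved.
\end{lemma}

\begin{proof}
Call $v\in\mathcal V$ \emph{blocked} if it meets $S\setminus Z$. Throughout this procedure, $S\setminus Z$ is covered by the clusters of this epoch's large pieces and those of all reserved pieces. These number $\tilde O(\rho^2)$ and have total size $\tilde O(\rho^3)$. Since clusters are nested or disjoint, a cluster $u$ meets at most $1+|u|/\rho$ members of $\mathcal V$. So the number of blocked clusters is at most a known bound $\beta\lesssim\rho^2$.

We process each family in rounds. Each round either settles pieces or declares them \emph{located}. A piece with $(A_v\cap Y_{K,v})\setminus Z=\emptyset$, where $K$ is its cell, is settled immediately. For the other pieces that are neither settled nor located, call this set the piece's \emph{item}. Suppose that there are $t\ge1$ items.

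\emph{Equal sums.} By dyadic grouping, some $m'$ cells hold at least $d$ items each, where $m'd\gtrsim t$. In each such cell $K$, Lemma~\ref{lem:sums} gives $d'=\lceil d/(2g^2)\rceil$ disjoint groups of items with a common total size $\sigma_K$. Apply the lemma again, to the numbers $\sigma_K$. It gives $m''\gtrsim m'$ disjoint sets of at most $g$ cells, over each of which the $\sigma_K$ sum to the same number $s$.

Within each set of cells, combine one group from every cell. This yields $m''$ \emph{bundles}. Each bundle uses at most $g$ cells and consists of $d'$ tuples. Each tuple consists of at most $g^2$ items of total size $s$. All $q=m''d'\gtrsim t$ tuples use disjoint sets of clusters. Guess $s$, $d'$ and $q$.

\emph{The search.} For each cell $K$, cluster $v\in K$ and positive size, run the base algorithm on $G[Y_{K,v}\setminus Z]$. Accept its output if it cuts weight at most $Rp$ there. An item cuts weight at most $p$ there, so its cell, cluster and size yield an accepted set. A \emph{candidate} consists of at most $g^2$ accepted sets, in distinct clusters, of total size $s$.

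Start with no cluster marked, and put $d''=\lceil d'/(2g^2)\rceil$. For each choice of at most $g$ cells, compute a maximal collection of candidates from these cells that use disjoint sets of unmarked clusters. If some collection has at least $d''$ members, record $d''$ of them, mark their clusters, and repeat.

Every $\lceil2q/d''\rceil$ consecutive records form a \emph{batch}. A batch has between $2q$ and $3q$ candidates and uses $\tilde O(m'')$ cells. Stop when $\lfloor\beta/q\rfloor+1$ batches are complete, or when no record can be made. Since $q\le2\rho^2$, only $\tilde O(\rho^2)$ clusters are marked.

\emph{All batches are completed.} At most $\beta$ recorded candidates use a blocked cluster. So some batch has at least $q$ candidates that use none, and these are disjoint from $S$. Guess this batch and acquire all its sets. The boundary of an accepted set lies in the union of $\partial Y_{K,v}$, $\partial Z$ and its cut in $G[Y_{K,v}\setminus Z]$. By Lemma~\ref{lem:cells} and $qp\le3C$, the cost is $\lesssim(\theta\rho+R)C$.

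In $S$, replace the $q$ tuples of items by $q$ of these disjoint candidates. This preserves $|S|$ and settles at least $q$ pieces, with $Y_v=Y_{K,v}$.

\emph{The search stops early.} For the cells of any bundle, the last maximal collection has fewer than $d'/(2g^2)$ candidates. It therefore uses fewer than $d'/2$ clusters. By maximality, each tuple of the bundle uses one of those clusters or a marked one. So at least $q/2$ items lie in marked clusters. Declare their pieces located.

In both cases $\gtrsim t$ items disappear, so $\tilde O(1)$ rounds exhaust the family.

\emph{Located pieces.} Let $K^*$ consist of all clusters ever marked for this level and this $p$, so $|K^*|\lesssim\rho^2$. Acquire the sets $X_v$ produced by $\Trim(K^*,\Ext,C/\rho,p)$. Since $p\le C/\rho$, this costs $\lesssim\theta\rho C$. By Lemma~\ref{lem:trim}, fewer than $\rho$ located pieces are not fitted, and we reserve those. The others are settled with $Y_v=X_v$, because their bodies lie in $Z$.

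There are $\tilde O(1)$ rounds in all. Each guesses $O(\log n)$ bits and enumerates tuples of length $O(\log^2n)$, so the time is quasi-polynomial.
\end{proof}

\subsection{Performance guarantee}

\begin{theorem}\label{thm:step}
\textsf{Exact-Cut} returns a set of exactly $k$ vertices with cut weight $\lesssim(\theta^2\rho+R)C_0$.
\end{theorem}

\begin{proof}
On the correct branch the purchases obey this bound, and finally $A=\emptyset$. Hence $S$ is covered by $Z$ and the sets $Y(v,p)$ of $\tilde O(\rho)$ reserved pieces. The clusters of one epoch are disjoint and lie strictly inside those of the previous epoch. So any root-to-leaf path contains $O(1/\eps)$ reserved clusters. Moreover, $S$ is a Boolean combination of acquired sets, pieces and bodies, so the unbought hyperedges it cuts weigh at most $C$.

Consider any selection of sets $Y(v,p)$ with $|v|\le2n/\rho$, at most one per cluster and $O(1/\eps)$ per path. It defines disjoint \emph{regions} of two kinds:
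\begin{itemize}
\item each acquired set, minus those acquired earlier;
\item each selected set, minus $Z$ and the sets selected at proper ancestors.
\end{itemize}
For a region $T$, let $c(T,\sigma)$ be the cost of the set of size $\sigma$ that the base algorithm finds in $G[T]$ with bought hyperedges deleted. We minimize
\begin{equation}\label{eq:dp}
\sum_{\text{selected }Y}w(\partial Y)+\sum_Tc(T,\sigma_T)\qquad\text{subject to}\qquad\sum_T\sigma_T=k.
\end{equation}
This is a dynamic program over the hierarchy. A state records a cluster, the selections at its ancestors, and the size to be taken within it. There are polynomially many states. Children, and the regions inside $Z$, are combined by the usual knapsack recurrence.

The union of the sets found has size $k$, and~\eqref{eq:dp} bounds the unbought weight that it cuts. Selecting the reserved sets and taking $\sigma_T=|S\cap T|$ gives value at most $\tilde O(\rho)\cdot4\theta C+RC$.
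\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Together with Appendix~\ref{app}, Theorem~\ref{thm:step} turns an algorithm with nondecreasing ratio $R(n)$ into one with ratio $\tilde O(n^{2\eps}\rho+R(2n^{3/4}))$.

Weighted graphs admit an $O(\log^2n)$ approximation for cutting off any prescribed number of vertices~\cite{FK}. Replacing each hyperedge by a star on its vertices changes cut weights by a factor of at most $n$. So we may start with $R(n)=\tilde O(n)$.

Since $(3/4)^5<1/4$, five applications give ratio $\tilde O(n^{2\eps}\rho)$. The time is quasi-polynomial in part (a). In part (b), Lemma~\ref{lem:large} is not used and the remaining guesses have polynomially many outcomes. Rescaling $\eps$ completes the proof.
\end{proof}

\appendix
\section{Simplifications}\label{app}

\subsection{Bounding the weights}

Delete hyperedges of weight zero. If the optimum is zero, solve a subset-sum problem on the component sizes. Otherwise guess $M$ between the optimum and twice the optimum. Cap the weights at $n^3M$, round them up to multiples of $M/|E|$, and rescale. The optimum grows by a factor of at most $3$, and no solution within a factor $n^2$ of it cuts a capped hyperedge. Finally, guess $C_0$.

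\subsection{Bounding $k$}

The minimum of $w(\partial X)/|X|$ over $0<|X|\le|V|/2$ can be approximated within $\gamma=O(\sqrt{\log n})$ in randomized polynomial time~\cite{LM}. Integer weights are represented by parallel hyperedges.

Start with the single part $V$. Whenever this algorithm finds, in a part $T$, a set $X$ with $|X|\le|T|/2$ that cuts weight at most $\gamma\rho C_0|X|/n$ in $G[T]$, split $T$ along $X$. A vertex is on the smaller side at most $\log_2n$ times, so the splits cost $\lesssim\rho C_0$.

In a final part $T$, every nonempty $X$ with $|X|\le|T|/2$ cuts weight more than $\rho C_0|X|/n$. Thus the smaller of $T\cap S^*$ and $T\setminus S^*$ has at most $n/\rho$ vertices.

Solve each $G[T]$ for every size up to $n/\rho$, with its own weight rounding and its own $C_0$, keeping the parameters $n$ and $\rho$. Then use a knapsack dynamic program to choose one of these sets, or its complement, in each part so that the sizes sum to $k$. The cuts of $S^*$ inside different parts are disjoint, so the approximation ratio increases only by an additive $\tilde O(\rho)$.

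\end{document}
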